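# Near Neighbors for All Symmetric and Unconditional Norms with O(log log d) Approximation and Logarithmic Query Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andoni, Nguyen, Nikolov, Razenshteyn and Waingarten gave a near neighbor data structure for every symmetric norm on $\mathbb R^d$. It has approximation $O_\varepsilon((\log\log n)^2\log\log d)$, space $d^{O(1)}n^{1+\varepsilon}$ and query time $d^{O(1)}n^\varepsilon$. They asked whether approximation $O(\log\log d)$ is possible. We show that it is, with the same space, with query time $d^{O(1)}\log n$, and for every norm invariant under sign changes. We also replace $d$ in the approximation by the dimension of the largest copy of $\ell_\infty$ spanned by disjointly supported vectors. For $\ell_p$ this gives the conjectured approximation $O(\log p)$ with logarithmic query time.

## 1. Introduction

In the $c$-approximate near neighbor problem ($c$-ANN), we preprocess a set $P$ of $n$ points in $(\mathbb R^d,\|\cdot\|)$. Given a query $q$ within distance $1$ of $P$, we must return a point of $P$ within distance $c$ of $q$, with probability at least $0.9$. We assume $n,d\ge3$. Logarithms are natural unless a base is shown.

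A norm is *unconditional* if it is invariant under sign changes of the coordinates. It is *symmetric* if it is also invariant under permutations of the coordinates. Unconditional norms include weighted symmetric norms and nested products of such norms, of any depth.

### Previous results

**Symmetric norms.** The best bound we know of is that of Andoni, Nguyen, Nikolov, Razenshteyn and Waingarten [1, Theorem 5.3]. It gives approximation $O(\varepsilon^{-5}(\log\log n)^2\log\log d)$, space $d^{O(1)}n^{1+\varepsilon}$ and query time $d^{O(1)}n^\varepsilon$. Approximation $O(\log\log d)$ is posed as an open question in [1, §1.5].

**The space $\ell_\infty$.** Indyk [2] obtained approximation $O(1+\log_\rho\log d)$ with space about $dn^\rho$ and query time $O(d\log n)$. This trade-off is optimal in restricted models, including deterministic decision trees [3, 4].

**Unconditional norms.** For this class we know only the bounds for arbitrary norms, due to Andoni, Naor, Nikolov, Razenshteyn and Waingarten. With query cost $d^{O(1)}n^\varepsilon$, they obtain approximation $O(\varepsilon^{-2}\log d)$ in the cell-probe model [5], and $\exp(\tilde O(\sqrt{\log d}))$ when computation is counted [6].

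**The spaces $\ell_p$, $p>2$.** When the query time is a small power of $n$, approximation $O(p)$ [5, 7] was improved to $O(\log p)$ by Andoni and Nosatzki [8]; see also [9]. With polynomial space and query time $\mathrm{poly}(d\log n)$, the best approximation depending only on $p$ is $p^{O(1)+\log\log p}$, due to Krauthgamer and Petruschka [10]. They state the conjecture that $O(\log p)$ is achievable in this regime.

### New results

We work on a real RAM with $\exp$, $\log$, random reals, and an oracle that evaluates the norm. For $\rho>1$ put $\varepsilon=\min\{\rho-1,1/2\}$. We write $C_\varepsilon$ for a factor $(1/\varepsilon)^{O(1/\varepsilon)}$. All constants in $O(\cdot)$ are absolute.

**Theorem 1.** *For every unconditional norm on $\mathbb R^d$ and every $\rho>1$, there is a $c$-ANN data structure with*
$$c=O(1+\log_\rho\log d),$$
*space and preprocessing time $C_\varepsilon d^{O(1)}n^\rho$, and query time $C_\varepsilon d^{O(1)}\log n$.*

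For fixed $\varepsilon$ and space $d^{O(1)}n^{1+\varepsilon}$, the comparison is as follows.

| | Norms | Approximation | Query time |
|---|---|---|---|
| [1] | symmetric | $O(\varepsilon^{-5}(\log\log n)^2\log\log d)$ | $d^{O(1)}n^\varepsilon$ |
| Theorem 1 | unconditional | $O(\varepsilon^{-1}\log\log d)$ | $d^{O(1)}\log n$ |

When $d=n^{o(1)}$, letting $\varepsilon\to0$ arbitrarily slowly gives space $n^{1+o(1)}$ and query time $n^{o(1)}$. A better order of approximation in Theorem 1 would improve Indyk's bound for $\ell_\infty$ itself.

For symmetric norms the oracle is not needed at query time. By [1, Theorem 4.2], such a norm is within a constant factor of an explicit symmetric norm described by $d^{O(1)}$ coefficients, and Theorem 1 can be applied to that norm.

Our second result adapts to the norm. Let $m$ be the least integer such that any $m$ disjointly supported vectors of norm at least $1$ have a sum of norm at least $2$. Then $2\le m\le d+1$. By minimality, the space contains $\ell_\infty^{m-1}$ with distortion at most $2$.

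**Theorem 2.** *For every unconditional norm and every $\rho>1$, the space and query bounds of Theorem 1 can be achieved with*
$$c=O\bigl(1+\log_\rho(\varepsilon^{-1}\log m)\bigr).$$
*For symmetric norms the preprocessing bound of Theorem 1 also holds. For other unconditional norms it is multiplied by $2^d$.*

For $\ell_p$ we have $m\le\lceil2^p\rceil$. This proves the conjecture stated in [10], with near-linear space.

**Corollary 3.** *For fixed $\varepsilon>0$ and all $p\ge2$, the space $\ell_p^d$ admits $O_\varepsilon(\log p)$-ANN with space and preprocessing time $d^{O(1)}n^{1+\varepsilon}$ and query time $d^{O(1)}\log n$.*

### Approach and credit

We maintain weights on the data points. The query repeatedly sends a random message, and each message multiplies the weights without increasing their total. We arrange that the expected gain in the log-weight of the near neighbor pays for the information cost of the message, up to a factor $a=\rho^{1/5}$. The log-weight starts at $0$ and never exceeds $\log n$, so the relevant transcripts fit in a tree of size about $n^\rho$.

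The main new step is the construction of the messages in Section 3. There are several levels, each defined by a convex program. The gain at one level cancels the cost at the previous level, and the remaining cost is discounted by $a^{-R}$, where $R$ is the number of levels.

Several ingredients come from earlier work. A chain of radii with geometrically growing information is the idea behind [2]. Centering at the coordinatewise median appears in [7, 9], and communication protocols are turned into data structures in [9, 11]. We use the Blahut–Arimoto iteration [12] and the Poisson functional representation of Li and El Gamal [13]. Our pruning rule resembles that of Ahle and Knudsen [14]. We prove the versions we need.

## 2. Preliminaries

Put
$$a=\rho^{1/5},\qquad \alpha=1-1/a .$$
Then $\alpha=\Theta(\varepsilon)$ and $\sum_{j\ge0}a^{-j}=1/\alpha$. We may assume $a\le d$, since both theorems already give $c=O(1)$ at $a=d$. We write $\mathsf{poly}$ for $(d/\alpha)^{O(1)}$, and fix
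$$N=2d,\qquad \eta=\alpha/60,\qquad \xi=\eta^4/N^2,\qquad \Gamma=N/\eta,\qquad\gamma=\alpha/16 .$$

Products of vectors are coordinatewise, and $\mathrm{KL}$ denotes relative entropy. An unconditional norm is monotone: $|u|\le|v|$ implies $\|u\|\le\|v\|$. After rescaling coordinates, every standard basis vector has norm $1$, so $\|v\|_\infty\le\|v\|\le\|v\|_1$.

We use two standard consequences of the ellipsoid method [15, Chapter 4]. Both algorithms are deterministic.

**(E1)** Let $[0,1/N]^N\subseteq K\subseteq[0,1]^N$ be a closed convex set given by a membership oracle. Let $f$ be a concave $L$-Lipschitz function given by an evaluation oracle. A point of $K$ maximizing $f$ up to additive error $\xi'$ can be found in time polynomial in $N$ and $\log(L/\xi')$.

**(E2)** For a norm normalized as above and $v\ne0$, a vector $y$ of dual norm at most $1$ with $\langle y,v\rangle\ge\|v\|/2$ can be found in time polynomial in the dimension.

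The following definition connects the two halves of the proof.

**Definition.** Let $\mu$ be a probability distribution with support $P'\subseteq P$. A *$c$-round for $\mu$* consists of:

- a *representative* $x^\circ\in P'$;
- a finite message set $\Omega$ with a *prior* distribution $\nu$ of full support;
- *multipliers* $L_x:\Omega\to(0,\infty)$ for $x\in P'$;
- an *encoder*, which assigns to each $q\in\mathbb R^d$ a distribution $\pi_q$ on $\Omega$.

These must satisfy three conditions.

**(R1)** $\mathbb E_{x\sim\mu}L_x(\omega)\le1$ for every $\omega\in\Omega$.

**(R2)** $\pi_q\le\Gamma\nu$ for every $q$.

**(R3)** If $x\in P'$, $\|q-x\|\le1$ and $\|q-x^\circ\|>c$, then
$$\mathbb E_{\omega\sim\pi_q}\log L_x(\omega)-\frac1a\,\mathrm{KL}(\pi_q\|\nu)\ \ge\ \gamma .$$

We also require that $|\Omega|\le\mathsf{poly}$, and that $\pi_q$ can be computed deterministically in time $\mathsf{poly}$ from $q$ and $\mathsf{poly}$ stored numbers.

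**Proposition 4.** *For every unconditional norm and every $\mu$, a $c$-round with $c=O(1+\log_\rho\log d)$ can be built deterministically in time $|P'|\cdot\mathsf{poly}$.*

**Proposition 5.** *Suppose that for every $\mu$ a $c$-round can be built deterministically in time $|P'|\cdot F\cdot\mathsf{poly}$, where $F\ge1$. Then there is a $c$-ANN data structure with space $C_\varepsilon d^{O(1)}n^\rho$, preprocessing time $F\,C_\varepsilon d^{O(1)}n^\rho$, and query time $C_\varepsilon d^{O(1)}\log n$.*

Together these propositions give Theorem 1.

## 3. Constructing a round

### 3.1 Centering and masks

Let $z$ be a coordinatewise median of $\mu$, and let $x^\circ$ be a point of $P'$ nearest to $z$. We take $c=2D+1$, where $D\ge1$ is chosen later.

Under the hypotheses of (R3),
$$\|q-z\|>D. \tag{1}$$
Otherwise $\|x^\circ-z\|\le\|x-z\|\le D+1$, which gives $\|q-x^\circ\|\le c$.

Let $H=[d]\times\{+,-\}$, so that $|H|=N$. Let $\mathsf u$ be the uniform distribution on $H$. For $v\in\mathbb R^d$ define $\hat v\in\mathbb R_+^H$ by
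$$\hat v_{(i,\pm)}=\max\{\pm(v_i-z_i),0\}.$$
Give $\mathbb R^H$ the normalized unconditional norm $\|y\|=\bigl\|(|y_{(i,+)}|+|y_{(i,-)}|)_{i\le d}\bigr\|$. Then
$$\|\hat v\|=\|v-z\|,\qquad \|\hat u-\hat v\|=\|u-v\|,\qquad \Pr_{x\sim\mu}[\hat x_h=0]\ge\tfrac12\quad(h\in H). \tag{2}$$

For $t\ge0$, define the compact convex set of *masks*
$$\Theta_t(v)=\{\theta\in[0,1]^H:\ \|\theta\hat v\|\le t\}.$$
Monotonicity and the triangle inequality give
$$\Theta_t(u)\subseteq\Theta_{t+1}(v)\qquad\text{whenever }\|u-v\|\le1. \tag{3}$$

### 3.2 Optimal masks and balanced priors

Let $\nu$ be a distribution of full support on $H$, and let $1\le\beta\le\mathsf{poly}$. Define
$$f_{\nu,\beta}(\theta)=-\log\sum_h\nu(h)e^{-\beta\theta_h},\qquad \pi^\theta(h)=\nu(h)\,e^{f_{\nu,\beta}(\theta)-\beta\theta_h}.$$
We call $\pi^\theta$ the *Gibbs distribution* of $\theta$. The function $f_{\nu,\beta}$ is concave and $\beta$-Lipschitz, and it takes values in $[0,\beta]$ on masks.

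For every distribution $\pi$ on $H$,
$$f_{\nu,\beta}(\theta)\le \mathrm{KL}(\pi\|\nu)+\beta\langle\pi,\theta\rangle,\qquad\text{with equality for }\pi=\pi^\theta. \tag{4}$$
Indeed, the difference of the two sides is $\mathrm{KL}(\pi\|\pi^\theta)$.

Call $\theta\in\Theta_t(v)$ *optimal for $(v,t,\nu,\beta)$* if
$$\beta\langle\pi^\theta,\theta'-\theta\rangle\le\xi\qquad\text{for all }\theta'\in\Theta_t(v). \tag{5}$$
By (4), an optimal mask satisfies
$$f_{\nu,\beta}(\theta')\le f_{\nu,\beta}(\theta)+\xi\qquad\text{for all }\theta'\in\Theta_t(v). \tag{6}$$

**Lemma 6.** *For $t\ge1$, an optimal mask can be computed in time $\mathsf{poly}$.*

*Proof.* Every mask satisfies $\theta_h\le b_h:=\min\{1,t/\hat v_h\}$, where $t/0=\infty$. In the variables $\theta_h/b_h$, the set $\Theta_t(v)$ lies between $[0,1/N]^N$ and $[0,1]^N$. By (E1) we can therefore find a mask $\theta$ maximizing $f=f_{\nu,\beta}$ up to error $\xi^2/(2\beta^2)$.

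Let $\theta'$ be any mask and put $s=\xi/\beta^2\le1$. By Hoeffding's lemma,
$$\frac{\xi^2}{2\beta^2}\ge f(\theta+s(\theta'-\theta))-f(\theta)=-\log\mathbb E_{h\sim\pi^\theta}e^{-s\beta(\theta'_h-\theta_h)}\ge s\beta\langle\pi^\theta,\theta'-\theta\rangle-\frac{s^2\beta^2}2 .$$
Rearranging gives (5). ∎

**Lemma 7.** *Given $t\ge1$ and $\beta$, we can compute in time $|P'|\cdot\mathsf{poly}$ a distribution $\nu\ge\eta\mathsf u$ and masks $\theta_x$, optimal for $(x,t,\nu,\beta)$, such that*
$$\mathbb E_{x\sim\mu}\exp\bigl(f_{\nu,\beta}(\theta_x)-\beta\theta_x(h)\bigr)\le e^{3\eta}\qquad\text{for all }h\in H.$$

*Proof.* Start with $\nu=\mathsf u$. Compute optimal masks $\theta_x$ with Gibbs distributions $\pi_x$, and set
$$\nu'=(1-\eta)\,\mathbb E_\mu\pi_x+\eta\mathsf u .$$
If $\nu'\le(1+\eta)\nu$, stop. In this case $\mathbb E_\mu\pi_x(h)/\nu(h)\le\frac{1+\eta}{1-\eta}\le e^{3\eta}$, as required. Otherwise replace $\nu$ by $\nu'$ and repeat.

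To bound the number of iterations, define
$$\Psi_x(\nu)=\max_{\theta\in\Theta_t(x)}f_{\nu,\beta}(\theta),\qquad \Phi(\nu)=(1-\eta)\,\mathbb E_\mu\Psi_x(\nu)+\eta\,\mathrm{KL}(\mathsf u\|\nu).$$
Then $\Phi\ge0$ and $\Phi(\mathsf u)\le\beta$. By (4) and (5),
$$\Psi_x(\nu')\le \mathrm{KL}(\pi_x\|\nu')+\beta\langle\pi_x,\theta_x\rangle+\xi\le\Psi_x(\nu)+\langle\pi_x,\log(\nu/\nu')\rangle+\xi .$$
Hence $\Phi(\nu')\le\Phi(\nu)-\mathrm{KL}(\nu'\|\nu)+\xi$.

If we did not stop, some $h$ has $\nu'(h)-\nu(h)>\eta^2/N$. Pinsker's inequality then gives $\mathrm{KL}(\nu'\|\nu)\ge2\xi$, so $\Phi$ drops by at least $\xi$. There are thus at most $1+\beta/\xi$ iterations. ∎

### 3.3 The levels

Fix an integer $R\ge1$ with $a^R\le\mathsf{poly}$, and a distribution $\nu_R\ge\eta\mathsf u$ on $H$. Both are chosen later.

**Data side.** For $1\le j<R$, apply Lemma 7 with $t=2j$ and $\beta=a^j$. This gives priors $\nu_j$ and masks $\theta_{x,j}\in\Theta_{2j}(x)$. Write $f_j=f_{\nu_j,a^j}$ for $1\le j\le R$, and $\psi_j(x)=f_j(\theta_{x,j})$ for $1\le j<R$.

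For $j=0$, let $\theta_{x,0}\in\Theta_0(x)$ be the indicator of $\{h:\hat x_h=0\}$, and let $\psi_0(x)=1/3$.

The multipliers of level $j\in\{1,\dots,R\}$ use the masks of index $j-1$:
$$L_x(j,h)=\exp\bigl(\psi_{j-1}(x)-a^{j-1}\theta_{x,j-1}(h)-3\eta\bigr).$$
They satisfy (R1). For $j\ge2$ this is Lemma 7. For $j=1$ it follows from (2) and $(1+e^{-1})/2\le e^{-1/3}$.

**Query side.** For $1\le j\le R$, the encoder computes a mask $\vartheta_j$ that is optimal for $(q,2j-1,\nu_j,a^j)$. Let $\pi_j$ be its Gibbs distribution. Only $z,\nu_1,\dots,\nu_R$ need to be stored for this computation.

For $x\in P'$, define the *surplus* of level $j$ as
$$s_j=\mathbb E_{h\sim\pi_j}\log L_x(j,h)-\frac1a\mathrm{KL}(\pi_j\|\nu_j).$$

**Lemma 8.** *If $\|q-x\|\le1$, then*
$$\sum_{j=1}^Ra^{1-j}s_j\ \ge\ \frac14-a^{-R}f_R(\vartheta_R).$$

*Proof.* The equality case of (4) gives $\mathrm{KL}(\pi_j\|\nu_j)=f_j(\vartheta_j)-a^j\langle\pi_j,\vartheta_j\rangle$. Therefore
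$$s_j=\psi_{j-1}(x)-\frac1af_j(\vartheta_j)-a^{j-1}\langle\pi_j,\theta_{x,j-1}-\vartheta_j\rangle-3\eta .$$
We now apply (3) in both directions.

- We have $\theta_{x,j-1}\in\Theta_{2j-1}(q)$. So (5) gives $a^{j-1}\langle\pi_j,\theta_{x,j-1}-\vartheta_j\rangle\le\xi$.
- For $j<R$ we have $\vartheta_j\in\Theta_{2j}(x)$. So (6) gives $f_j(\vartheta_j)\le\psi_j(x)+\xi$.

Since $\xi\le\eta$, it follows that
$$s_j\ge\psi_{j-1}(x)-\frac{\psi_j(x)}a-5\eta\quad(j<R),\qquad s_R\ge\psi_{R-1}(x)-\frac{f_R(\vartheta_R)}a-5\eta .$$
Multiply by $a^{1-j}$ and sum. The sum telescopes, and $\psi_0(x)-5\eta/\alpha=1/4$. ∎

### 3.4 Proof of Proposition 4

Take
$$\nu_R=\mathsf u,\qquad R=\lceil\log_a(16\log N)\rceil,\qquad D=32R .$$
Let $\Omega=[R]\times H$, and let $g_j$ be the probabilities proportional to $a^{1-j}$. Set
$$\nu(j,h)=g_j\nu_j(h),\qquad \pi_q(j,h)=g_j\pi_j(h).$$
We have checked (R1), and (R2) holds because $\nu_j(h)\ge1/\Gamma$.

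Assume the hypotheses of (R3). By monotonicity, $\min_h\vartheta_R(h)\cdot\|\hat q\|\le\|\vartheta_R\hat q\|\le2R$. Together with (1), this gives
$$a^{-R}f_R(\vartheta_R)\le a^{-R}\log N+\min_h\vartheta_R(h)\le\frac1{16}+\frac{2R}D=\frac18 .$$
The left side of (R3) equals $\sum_jg_js_j$. By Lemma 8 and $\sum_ja^{1-j}\le1/\alpha$, it is at least $\alpha/8\ge\gamma$.

Finally, $c=64R+1=O(1+\log_\rho\log d)$. Both $R$ and $a^R$ are at most $\mathsf{poly}$, so Lemmas 6 and 7 give the time bounds. ∎

## 4. From rounds to a data structure

This section proves Proposition 5. Put
$$T=\lceil200/\alpha^2\rceil,\qquad\kappa=\log(2T/\alpha),\qquad B=(1+\kappa)/\alpha,\qquad\Delta=(a-1)\log n .$$
Then $\kappa\ge1$ and $1+\kappa\le7+3\log(1/\alpha)\le\gamma T$. In particular, $e^B\le C_\varepsilon$.

We first allow infinitely many random samples at each node, and truncate in §4.4.

### 4.1 The tree

For a nonzero weight vector $w\in\mathbb R_+^P$, *the round of $w$* is the round built for the distribution proportional to $w$.

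A *trajectory from $w$* is a random sequence $Z=(\omega_1,\dots,\omega_T)$ generated as follows. Start with $w^0=w$. At step $i$, draw $\omega_i$ from the prior of the round of $w^{i-1}$. Using the multipliers of that round, set
$$w^i(x)=w^{i-1}(x)\,L_x(\omega_i).$$
The support does not change, and by (R1) the total weight does not increase. With each trajectory we store its messages, and the representatives, priors and encoders of the rounds of $w^0,\dots,w^T$.

Each node $v$ of the tree has a weight vector $w_v$ and a *price* $C_v$. The root has all weights equal to $1$ and price $0$. At each node we independently generate:

- independent trajectories $Z_1,Z_2,\dots$ from $w_v$;
- the arrival times $t_1<t_2<\cdots$ of a Poisson process of rate $1$.

For $k\ge1$ and $1\le i\le T$, the child $(k,i)$ of $v$ has price
$$C=C_v+a\log k+\kappa .$$
Its weight vector is the vector $w^i$ of $Z_k$, with every entry below $\exp(C/a^3-\Delta)$ replaced by zero. A child whose weight vector is zero is discarded.

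Call $x$ *live* at $v$ if $w_v(x)>0$, and let $n_v$ be the number of live points.

**Lemma 9.** *We always have $\sum_vn_v\le2n^{a^4}$. Every root-to-leaf path has at most $b:=1+a^4\log n$ nodes.*

*Proof.* The total weight at any node is at most $n$. Hence $1\le n_v\le ne^{\Delta-C_v/a^3}$, and so
$$1\le n_v\le n_v^{a^3}\le n^{a^4}e^{-C_v}.$$
Thus $C_v\le a^4\log n$. Each edge raises the price by at least $1$, which bounds the depth.

Since $\sum_kk^{-a}\le1/\alpha$, we have $\sum_{k,i}e^{-a\log k-\kappa}\le1/2$. Summing over depths gives $\sum_ve^{-C_v}\le2$, which proves the first claim. ∎

### 4.2 The query algorithm

Fix a query $q$ and a node $v$. For a trajectory $Z$ from $w_v$, let $r_i$ be the product of the ratios $\pi_q(\omega_j)/\nu(\omega_j)$ over $j\le i$. Each ratio is taken in the round from which $\omega_j$ was drawn, and $r_0=1$.

Let $\tau$ be the first $i\ge0$ for which one of the following holds:

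1. the representative of the round of $w^i$ is within distance $c$ of $q$ (a *hit*);
2. $r_i\ge e^B$;
3. $i=T$.

Put $r(Z)=r_\tau$. By (R2), $r(Z)\le r_{\max}:=\Gamma e^B$.

The query starts at the root. At each node it finds the index $k^*$ minimizing the *score* $t_k/r(Z_k)$. To do so, it inspects $k=1,2,\dots$ until $t_k$ exceeds $r_{\max}$ times the best score so far. No later index can have a smaller score.

If $Z_{k^*}$ stops with a hit, the query returns that representative. Otherwise it moves to the child $(k^*,\tau)$, and it fails if that child was discarded. Any returned point is a correct answer.

Let $\mathbb Q$ be the law of a trajectory from $w_v$. Under $\mathbb Q$, the sequence $(r_i)$ is a martingale of mean $1$. Hence $\mathbb P(Z)=r(Z)\mathbb Q(Z)$ is a probability law. Under $\mathbb P$, each message up to time $\tau$ is drawn from the distribution $\pi_q$ of its round.

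The next lemma is the Poisson functional representation [13].

**Lemma 10.** *The selected trajectory $Z^*=Z_{k^*}$ has law $\mathbb P$, and $\mathbb E[k^*\mid Z^*]\le1+r(Z^*)$. The expected number of inspected indices is at most $r_{\max}+2$.*

*Proof.* There are finitely many possible trajectories $Z$. The arrivals labeled by each $Z$ form independent Poisson processes of rates $\mathbb Q(Z)$. The best score with label $Z$ is therefore exponential with rate $\mathbb P(Z)$, and is infinite if this rate is zero. So $Z^*$ has law $\mathbb P$, and the minimum score $S$ is exponential with mean $1$ and independent of $Z^*$.

Conditioned on $(S,Z^*)$, the other arrivals form the original Poisson process restricted to $\{(t,Z):t>S\,r(Z)\}$. The expected number of them up to any time $t$ is thus at most $t$.

The selected arrival occurs at time $S\,r(Z^*)$, which gives the bound on $k^*$. The inspection stops at the first arrival after time $S\,r_{\max}$, which gives the last claim. ∎

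### 4.3 Success probability

Fix $x\in P$ with $\|q-x\|\le1$. Suppose the query is at a node $v$ where $x$ is live, and condition on the history so far. The randomness at $v$ is fresh.

Using the selected trajectory, define
$$Y=\log w_v(x)-\frac{C_v}{a^3},\qquad Y'=\log w^\tau(x)-\frac{C_v+a\log k^*+\kappa}{a^3}.$$
We always have $Y'\le\log n$. If there is no hit and $Y'\ge-\Delta$, then $x$ is live at the next node, and the value of $Y$ there is $Y'$.

The event $\{i\le\tau\}$ is determined by $\omega_1,\dots,\omega_{i-1}$. On this event the round of $w^{i-1}$ is not a hit, so (R3) applies to it. Summing (R3) over these steps under $\mathbb P$ gives
$$\mathbb E\log\frac{w^\tau(x)}{w_v(x)}\ge\frac1a\mathbb E\log r+\gamma\,\mathbb E\tau .$$

Let $G=\mathbb E\log(1+r)$. Lemma 10 and Jensen's inequality give $\mathbb E\log k^*\le G$. Also $\mathbb E_{\mathbb P}[1/r]\le1$ and $\log(1+r)\le\log r+1/r$, so $\mathbb E\log r\ge G-1$. Hence
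$$\mathbb E[Y'-Y]\ge\frac{G-1}a+\gamma\,\mathbb E\tau-\frac{aG+\kappa}{a^3}\ge\frac1a\,\mathbb E\bigl[\alpha\log(1+r)+\gamma\tau-(1+\kappa)\bigr].$$
If there is no hit, then $r\ge e^B$ or $\tau=T$. In either case the last bracket is nonnegative. Therefore
$$\mathbb E[Y'-Y]\ge-(1+\kappa)\Pr[\text{hit}]. \tag{7}$$

Follow the query from the root, where $Y=0$, until there is a hit or $Y'<-\Delta$. By Lemma 9 this takes at most $b$ steps. Let $s$ be the probability of ending with a hit. Summing (7) over the steps gives
$$-(1+\kappa)s\le\mathbb E\,Y'_{\rm final}\le s\log n-(1-s)\Delta .$$
The query therefore succeeds with probability at least
$$s\ge\frac{\Delta}{\Delta+\log n+1+\kappa}\ge s_0:=\frac\alpha{2+\kappa}.$$

### 4.4 Truncation and resources

By Lemmas 9 and 10, a query inspects at most $b(r_{\max}+2)$ trajectories in expectation. Put
$$M=\lceil2b(r_{\max}+2)/s_0\rceil\le C_\varepsilon d^{O(1)}\log n .$$
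At each node, generate only the first $M$ trajectories and the corresponding children. Abort a query that needs more than $M$ inspections in total. By Markov's inequality, the success probability remains at least $s_0/2$. Using $\lceil6/s_0\rceil$ independent trees raises it above $0.9$.

A query takes time $M\cdot\mathsf{poly}$. A node occupies space $M\cdot\mathsf{poly}$ and is built in time $n_vMF\cdot\mathsf{poly}$. By Lemma 9, the total space is $n^{a^4}M\cdot\mathsf{poly}$, and the preprocessing time is $n^{a^4}MF\cdot\mathsf{poly}$.

Finally, $\log n\le n^{a-1}/\alpha$ and $a^4+a-1\le a^5=\rho$. This proves Proposition 5, and hence Theorem 1. ∎

## 5. Replacing the dimension by $m$

The dimension entered the approximation only through the term $\log N$ in §3.4. We now add one more level, whose surplus pays for $f_R(\vartheta_R)$ up to a term depending only on $m$ and $\alpha$.

Let $v\ge0$ be a nonzero vector in $\mathbb R^d$ or $\mathbb R^H$. Take $y$ from (E2), and let $\lambda[v]$ be the probability distribution proportional to $|y|v$. This is an approximate form of the support map used by Odell and Schlumprecht [16]. The distribution $\lambda[v]$ is supported on the support of $v$. By unconditionality,
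$$\langle\lambda[v],\theta\rangle\le\frac{2\|\theta v\|}{\|v\|}\qquad\text{for all }\theta\ge0. \tag{8}$$

Put
$$\delta=\alpha/4,\qquad\zeta=\delta/8,\qquad K=m^{\lceil\log_2(64/\zeta)\rceil},\qquad\Lambda=2K^2 .$$

### 5.1 A control measure

**Lemma 11.** *For every $v\in\mathbb R^d_+$ there is a distribution $\sigma$ on $[d]$ such that, for all $S\subseteq[d]$,*
$$\sigma(S)\le1/\Lambda\quad\Longrightarrow\quad\|\mathbf 1_Sv\|\le\zeta\|v\|. \tag{9}$$
*It can be computed in time $2^d\cdot\mathsf{poly}$, and in time $\mathsf{poly}$ if the norm is symmetric.*

*Proof.* The case $v=0$ is trivial, so assume $\|v\|=1$. We use a *search procedure* that, given $\sigma$, either certifies (9) or returns a set $S$ with $\sigma(S)\le1/\Lambda$ and $\|\mathbf 1_Sv\|\ge\zeta/8$. Exhaustive search is one such procedure.

Start with $\sigma$ uniform. After the procedure has returned $S_1,\dots,S_k$, let $\lambda_i=\lambda[\mathbf 1_{S_i}v]$ and call it again with $\sigma=\frac1k\sum_{i\le k}\lambda_i$.

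Suppose $k\le K$ sets have been returned. For $i<j\le k$ we have $\lambda_i(S_j)\le K/\Lambda=1/(2K)$. So the disjoint sets
$$S_i'=S_i\setminus\bigcup_{i<j\le k}S_j$$
satisfy $\lambda_i(S_i')\ge1/2$. By (8), $\|\mathbf 1_{S_i'}v\|\ge\zeta/32$. In particular these sets are nonempty, so $k\le d$.

Iterating the definition of $m$ shows that $m^g$ disjointly supported vectors of norm at least $t$ have a sum of norm at least $2^gt$. Thus $k=K$ would give $\|v\|\ge2$, a contradiction. The procedure therefore certifies (9) within $d+1$ calls.

It remains to give a fast search procedure for symmetric norms. Let $J=\lceil\log_2(2d/\zeta)\rceil$ and $U_l=\{i:v_i>2^{-l}\}$ for $1\le l\le J$. Enumerate the nondecreasing sequences $(k_l)_{l\le J}$ in which each $k_l\le|U_l|$ is zero or a power of two. There are at most $2^{J+\log_2d+2}\le\mathsf{poly}$ of them.

For each sequence, find a set $S'$ of least $\sigma$-measure such that $|S'\cap U_l|\ge k_l$ for all $l$. This is a minimum-cost bipartite matching problem: with $k_0=0$, there are $k_l-k_{l-1}$ slots that must be filled from $U_l$. Return $S'$ if it meets the two requirements of the search procedure. If no sequence succeeds, certify (9).

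To prove correctness, suppose $S$ violates (9). The coordinates outside $U_J$ have total norm at most $d2^{-J}\le\zeta/2$, so $\|\mathbf 1_{S\cap U_J}v\|\ge\zeta/2$. Consider the sequence obtained by rounding each $|S\cap U_l|$ down to zero or a power of two. Its set $S'$ satisfies $\sigma(S')\le\sigma(S)$ and $|S'\cap U_l|\ge|S\cap U_l|/2$ for all $l$.

Let $u$ and $u'$ be the decreasing rearrangements of $\mathbf 1_{S\cap U_J}v$ and $\mathbf 1_{S'}v$. If $u_j\in(2^{-l},2^{1-l}]$, then $|S'\cap U_l|\ge\lceil j/2\rceil$, and so $u_j\le2u'_{\lceil j/2\rceil}$. Splitting $u$ into its odd and even positions and using symmetry gives $\|u\|\le4\|u'\|$. Hence $\|\mathbf 1_{S'}v\|\ge\zeta/8$, and this sequence succeeds. ∎

For each $x\in P'$, apply Lemma 11 to $|x-z|$. Transfer the resulting distribution to $H$ by sending $i$ to $(i,+)$ if $x_i\ge z_i$, and to $(i,-)$ otherwise. This gives a distribution $\sigma_x$ on $H$ such that, for all $S\subseteq H$,
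$$\sigma_x(S)\le1/\Lambda\quad\Longrightarrow\quad\|\mathbf 1_S\hat x\|\le\delta\|\hat x\|/8. \tag{10}$$

### 5.2 The extra level

Use the levels of §3.3 with
$$\nu_R=\tfrac12\mathbb E_\mu\sigma_x+\tfrac12\mathsf u,\qquad R=\Bigl\lceil\log_a\frac{16\log(16\Lambda)}\delta\Bigr\rceil,\qquad D=\max\{128R,\,4/\delta\}.$$

The extra level, denoted $*$, has message set $H\cup\{\bot\}$. Its prior and multipliers are
$$\nu_*(h)=\frac{\nu_R(h)}2,\qquad\nu_*(\bot)=\frac12,\qquad L_x(*,h)=\frac12+\frac{\sigma_x(h)}{4\nu_R(h)},\qquad L_x(*,\bot)=1 .$$
These multipliers satisfy (R1), and $\nu_*\ge1/(4N)\ge1/\Gamma$.

The encoder computes $\lambda=\lambda[\hat q]$, taking $\lambda=\mathsf u$ if $\hat q=0$. Put
$$W(h)=\log\max\{1,\lambda(h)/\nu_R(h)\},$$
and let $A$ be the least median of $W$ under $\lambda$. Define
$$\pi_*(h)=\begin{cases}\lambda(h)&\text{if }W(h)\le A,\\ \lambda(h)A/W(h)&\text{if }W(h)>A,\end{cases}$$
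and give the remaining probability to $\bot$. The surplus of this level is
$$s_*=\mathbb E_{\pi_*}\log L_x(*,\cdot)-\frac1a\mathrm{KL}(\pi_*\|\nu_*).$$

**Lemma 12.** *Under the hypotheses of (R3),*
$$f_R(\vartheta_R)\le A+\log2+\frac{8Ra^R}D\qquad\text{and}\qquad s_*\ge\delta A-\log(8\Lambda).$$

*Proof.* Let $\lambda'$ be $\lambda$ conditioned on $\{W\le A\}$. Then $\lambda'\le2\lambda$, so $\mathrm{KL}(\lambda'\|\nu_R)\le A+\log2$. By (8) and (1), $\langle\lambda',\vartheta_R\rangle\le8R/D$. The first inequality now follows from (4).

For the second inequality, let $E=\{h:\lambda(h)>\Lambda\sigma_x(h)\}$. Then $\sigma_x(E)\le1/\Lambda$. Using (8), (10) and $\|\hat x\|\le2\|\hat q\|$, we get
$$\lambda(E)\le\frac{2(\|\mathbf 1_E\hat x\|+1)}{\|\hat q\|}\le\frac\delta2+\frac2D\le\delta .$$

Put
$$V=\sum_{h\in H}\pi_*(h)W(h)=\mathbb E_\lambda\min\{W,A\}\ge A/2 .$$
Since $\pi_*(h)\le\lambda(h)$ on $H$, we have $\mathrm{KL}(\pi_*\|\nu_*)\le V+\log2$.

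Every multiplier of this level is at least $1/2$. For $h\notin E$ we also have $L_x(*,h)\ge\lambda(h)/(4\Lambda\nu_R(h))$, and hence $\log L_x(*,h)\ge W(h)-\log(4\Lambda)$. Since $\pi_*(h)W(h)\le A\lambda(h)$,
$$\mathbb E_{\pi_*}\log L_x(*,\cdot)\ge V-A\lambda(E)-\log(4\Lambda)\ge V-\delta A-\log(4\Lambda).$$
Thus $s_*\ge\alpha V-\delta A-\log(8\Lambda)\ge\delta A-\log(8\Lambda)$. ∎

### 5.3 Proof of Theorem 2

Combine the levels as in §3.4, now giving level $j\le R$ weight $a^{1-j}$ and level $*$ weight $a^{-R}/\delta\le1$. The total weight is at most $2/\alpha$. Conditions (R1) and (R2) hold level by level.

Assume the hypotheses of (R3) and apply Lemmas 8 and 12. The terms involving $A$ cancel, leaving
$$\sum_{j=1}^Ra^{1-j}s_j+\frac{a^{-R}}\delta s_*\ \ge\ \frac14-\frac{8R}D-\frac{a^{-R}\log(16\Lambda)}\delta\ \ge\ \frac18 .$$
After dividing by the total weight, the left side of (R3) is at least $\alpha/16=\gamma$. We have therefore built a $c$-round with $c=2D+1$.

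We have $\log\Lambda=O(\log m\cdot\log(1/\delta))$ and $1/\alpha\le1+1/\log a$. Hence
$$c=O(R+1/\alpha)=O\bigl(1+\log_\rho(\varepsilon^{-1}\log m)\bigr).$$
Both $R$ and $a^R$ are at most $\mathsf{poly}$. Lemma 11 is used only in preprocessing, and the encoder still needs only $z,\nu_1,\dots,\nu_R$. Proposition 5 now applies, with $F=1$ for symmetric norms and $F=2^d$ in general. This proves Theorem 2 and Corollary 3. ∎
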